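\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Slow}{\mathrm{Slow}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Early}{\mathrm{Early}}

\begin{document}
\title[Viana maps without domination]{Positive Lyapunov exponents for quadratic maps driven by arbitrarily weakly expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Viana map $(\te,x)\mapsto(\beta\te \bmod 1,\ a-x^2+\e\vp(\te))$ has two positive Lyapunov exponents almost everywhere for all slopes $\beta>1$ close to $1$. Here $a\in(1,2)$ is any Misiurewicz--Thurston parameter, $\vp$ is any non-constant periodic analytic function, and $\e$ is small. In this regime the base does not dominate the fibres. No parameter exclusion or genericity assumption is used. The expansion holds along the orbit of every given point $x$, in particular the critical point, for almost every $\te$.
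\end{abstract}
\maketitle

\section{Introduction}
Let $Q(x)=a-x^2$, $1<a<2$, be a {\em Misiurewicz--Thurston map}, i.e., the critical point $0$ is strictly pre-periodic. Let $\vp:\mathbb R\to\mathbb R$ be real analytic, $1$-periodic and non-constant, and let $g(\te)=\beta\te\bmod1$, $\beta>1$. For small $\e>0$ the {\em Viana map}
$$F(\te,x)=\big(g(\te),\,Q(x)+\e\vp(\te)\big)$$
sends $[0,1)\times X$ into itself, where $X=[-\sqrt{2a},\sqrt{2a}]$. We write $(\te_n,x_n)=F^n(\te,x)$.

For fixed $x$, one can regard $(x_n)$ as the orbit of a specified point in a family with parameter $\te$. For transversal families of piecewise expanding maps, Schnellmann \cite{S3} described such orbits for almost every parameter by freezing the parameter on small intervals. He asked what happens in the presence of a quadratic critical point. There the first difficulty is expansion itself. In the quadratic family it fails on an open and dense set, and parameters have to be excluded (see \cite{BC}, and \cite{ABP} for an invariance principle on a set of remaining parameters).

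Viana \cite{Vi} discovered that no exclusion is needed if the parameter is moved by a strongly expanding map. For $\vp(\te)=\sin2\pi\te$ and integers $\beta\ge16$, he showed that $F$ has two positive Lyapunov exponents almost everywhere. It is natural to ask how much expansion the base needs. Buzzi, Sester and Tsujii \cite{BST} reached $\beta=2$. Schnellmann \cite{S1} treated all real $\beta>R_0$, for some $R_0=R_0(a)\in(1,2)$. Huang and Shen \cite{HS} allowed any non-constant analytic $\vp$ for integer $\beta$, and bases which are iterates of quadratic maps are studied in \cite{S2,GS}. All these papers rely on {\em domination}: the base expands more than the fibres, so that the images of a horizontal curve stay almost horizontal. Finding attractors with critical points and positive exponents but without a dominated splitting is singled out as a challenge in \cite{Va}.

Our main result says that the expansion of the base can be arbitrarily weak.

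\begin{theorem}\label{t.intro}
There are $\la=\la(a)>0$ and $\beta_0=\beta_0(a,\vp)\in(1,e^{\la/100})$ such that the following holds for each $\beta\in(1,\beta_0)$ and all sufficiently small $\e>0$. For every $x\in X$ and Lebesgue almost every $\te$, we have $|x_n|\ge\exp(-n^{\sigma})$ for all large $n$, where $\sigma=10^{-8}$, and
$$\liminf_{n\to\infty}\frac1n\sum_{0\le k<n,\ x_k\ne0}\log|2x_k|\ \ge\ \frac\la2 .$$
\end{theorem}

The fibre exponent is thus at least $50$ times the exponent $\log\beta$ of the base. The fibres do not dominate either, since their derivative vanishes at $x=0$.

\begin{corollary}\label{c.acip}
The maps in Theorem~\ref{t.intro} have two positive Lyapunov exponents Lebesgue almost everywhere. They admit finitely many ergodic absolutely continuous invariant probability measures, and the basins of these measures cover almost all of $[0,1)\times X$.
\end{corollary}

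\begin{proof}
Almost no orbit meets $x=0$, and $DF$ is triangular. This gives the first claim. By \cite[Theorem~A]{AS}, the second claim holds for a skew product of quadratic maps over an ergodic, almost everywhere continuous base, provided the lower fibre exponent is almost everywhere above a positive constant. We apply this to the Parry measure of $g$, which is equivalent to Lebesgue measure.
\end{proof}

\begin{remark}
Let $\vp$ be a trigonometric polynomial. For $k\ge1$, the function $\te\mapsto x_k$ is piecewise an exponential sum with top frequency $2^{k-1}\deg\vp$, so it has finitely many zeros. Taking $x=0$, we get the Collet--Eckmann condition $|\partial x_{n+1}/\partial x_1|\ge C(\te)e^{\la n/3}$, with $C(\te)>0$, for almost every $\te$.
\end{remark}

Two difficulties appear when $\beta$ is close to $1$. First, the parameter $a+\e\vp(\te_n)$ drifts slowly through the periodic windows near $a$. Whatever one would like to exclude is visited by almost every orbit of $g$. Each passage through the critical point can double the logarithmic contraction, so $m$ consecutive passages can cause a loss of order $2^m$. We show that such a chain of passages has probability at most $e^{-Cm}$, with $C$ very large. To do so we prove that a long critical return either has stretched exponentially small probability or contains a long chain of shorter returns, and we sum over the resulting trees.

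Second, transversality can fail: the derivative of $x_n$ in $\te$ may cancel. We use analyticity, the expansion of $g$ and its discontinuity to show that a curve cannot stay flat for long.

Several tools come from earlier work. The local comparison of parameter and phase space follows the idea of \cite{BC,S3}, with the distortion scale of Tsujii \cite{Ts}. Lemma~\ref{l.jump} is a nested intervals argument of the kind used in \cite{Ts,BGS}. Counting the critical points met by a pull-back goes back to \cite{CJY,PR}. The bookkeeping in Lemma~\ref{l.thick} is in the spirit of Yomdin \cite{Y}.

We do not treat the slopes $\beta_0\le\beta\le R_0$. Nor do we prove uniqueness of the measure in Corollary~\ref{c.acip}, or limit laws as in \cite{S3}.

In Section~\ref{s.main} we state a criterion which derives the conclusion of Theorem~\ref{t.intro} from three conditions. They are verified in Section~\ref{s.mt}. Section~\ref{s.prel} collects estimates for a frozen parameter and defines the exceptional parameter sets. Sections~\ref{s.switch} and~\ref{s.proof} contain the proof of the criterion.

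\section{Main statement}\label{s.main}
Let $a,\beta\in(1,2)$. The Misiurewicz--Thurston property is used only in Section~\ref{s.mt}. Rescaling $\e$, we assume that $\vp$ is holomorphic with $|\vp|,|\vp'|\le1$ on a strip $|\operatorname{Im}z|\le b$, where $b<1$. Set
$$\ell=\log(1/\e),\qquad N=\lceil\exp(\ell^{1/4})\rceil .$$
Positive constants $C,c$ may change from line to line. They may depend on $a,\vp,\beta$ and on the constants $\la,\kappa$ below, but not on $\e$, which is always taken sufficiently small.

For $s\le t$, let $f_{s,t}$ be the composition of the maps $Q+\e\vp(\te_k)$, $s\le k<t$, so that $f_{s,t}(x_s)=x_t$. Without an argument, $f'_{s,t}$ means $f_{s,t}'(x_s)$. The {\em depth} at time $t$ is $d_t=\max(0,-\log|x_t|)$.

\subsection{Cylinders}
A {\em $k$-cylinder} is a maximal interval on which $g,\dots,g^k$ are continuous. There are at most $C\beta^k$ of them, and $g^k$ maps each one affinely onto an interval $[0,y)$. Hence
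\begin{equation}\label{e.cyl}
\te_k\ge\beta^kw\quad\Longrightarrow\quad[\te-w,\te]\text{ lies in one $k$-cylinder.}
\end{equation}
Let $\mathcal L$ be the transfer operator of $g$. By the Lasota--Yorke inequality \cite{LY}, there is $K\ge1$ such that $\mathcal L^k1\le K$ for all $k$, and
\begin{equation}\label{e.ly}
\mathcal L^k1_E\le Kp\qquad\text{for }k\ge K(1+\log(M/p)),
\end{equation}
whenever $E$ is a union of $M$ intervals and $|E|\le p\le1$. A time $j$ is {\em late} for an interval $I$ if $j\ge K(1-\log|I|)$. In that case $|I\cap g^{-j}E|\le K|I||E|$ for all measurable $E$. Increasing $K$, we also have $\beta^{-j}\le|I|$.

We often use the following {\em covering principle}. Suppose each point of $E\subset I$ lies in an interval $J$ with $0<|J|\le|I|$ and $|J\cap E|\le p|J|$. Then $|E|\le6p|I|$, as one sees by passing to a subcover of multiplicity two.

\subsection{Curves}
A {\em curve of size} $S\ge0$ consists of an interval $I\subset[0,1)$ of length $be^{-S}$ and a holomorphic function $\gamma$ on the complex $|I|$-neighbourhood of $I$, with $|\gamma|\le4$ and $\gamma(I)\subset X$. A constant $x\in X$ gives finitely many curves of size $0$ covering $[0,1)$.

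For $\te\in I$ we consider the orbit of $(\te,\gamma(\te))$ and its continuation
$$x_0(z)=\gamma(z),\qquad x_{k+1}(z)=Q(x_k(z))+\e\vp\big(\te_k+\beta^k(z-\te)\big).$$
The function $x_k(z)$ depends only on the $k$-cylinder of $\te$. Let $\vr_k(\te)$ be the largest $\vr\le\min(|I|,b\beta^{-k})$ such that $|x_k|\le4$ on the disc $D(\te,\vr)$. The {\em steepness} at time $k$ is
$$\alpha_k=\log\big(b/(\beta^k\vr_k)\big)\ge0 .$$
We have $\alpha_0=S$. The Schwarz lemma gives $\vr_{k+1}\ge\vr_k/100$, so $\alpha_{k+1}\le\alpha_k+5$. By Cauchy's estimates,
\begin{equation}\label{e.cauchy}
|x_k'(\te)|\le4/\vr_k,\qquad|x_k''|\le32/\vr_k^2\ \text{ on }D(\te,\vr_k/2).
\end{equation}
Let $q=\lceil2/\log\beta\rceil$. The time $k$ is {\em thick} if $\sup_{D(\te,\vr_k/2)}\vr_k|x_k'|\ge5^{-q}$. At a thick time, Cartan's estimate for bounded holomorphic functions gives, for all $u>0$,
\begin{equation}\label{e.cartan}
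|\{z\in[\te-\vr_k/4,\te]:\vr_k|x_k'(z)|\le u\}|\le Cu^c\vr_k .
\end{equation}
Let $\pi(S,\tau)$ be the supremum, over all curves of size $S$, of the relative measure in $I$ of the set $\{\te:\alpha_k\le S\text{ for all }k\le\tau\}$.

\subsection{Main statement}
Fix $\la,\kappa\in(0,1)$. The first condition asks for expansion away from the critical point.
\begin{itemize}
\item[(I)] We have $\log\beta\le\la/4$. If $x_s\in X$ and $|x_k|\ge\sqrt\e$ for $s\le k<t$, then $|f'_{s,t}|\ge\e e^{\la(t-s+1)}$.
\end{itemize}
Cutting an arbitrary orbit in $X$ at its visits to $(-\sqrt\e,\sqrt\e)$, we deduce
\begin{equation}\label{e.exp}
\log|f'_{s,t}|\ge\la(t-s)-\ell-3\sum_{s\le k<t,\ d_k>\ell/2}d_k .
\end{equation}
The other two conditions concern finitely many iterates. They say that early critical returns are rare, and that curves tend to become steep.
\begin{itemize}
\item[(II)] The set of $\te$ such that $|f_{0,n}(0)|\le2\e^{1/3}$ for some $1\le n\le N$ has measure at most $\e^\kappa$. Every such $n$ is at least $\kappa\ell$.
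\item[(III)] $\pi(S,S^2)\le1/2$ for all integers $N^{1/5}\le S\le N$.
\end{itemize}

\begin{theorem}\label{t.main}
Given $a,\vp,\beta,\la,\kappa$, there is $\e_0>0$ such that, if $\e\le\e_0$ and conditions {\rm(I)--(III)} hold, then the conclusion of Theorem~\ref{t.intro} holds.
\end{theorem}

We end this section with three lemmas on curves which do not use (I)--(III).

\begin{lemma}\label{l.thick}
Let $S\ge0$. If no thick time $k\in[k_1,k_2]$ has $\alpha_k\ge S$, then
$$\alpha_k\le\max\big(S+7,\ \alpha_{k_1}+2-(k-k_1)/q\big),\qquad k_1\le k\le k_2 .$$
\end{lemma}

\begin{proof}
Suppose $k$ is not thick. Then $|x_k(z)-x_k(\te)|\le5^{-q}/2$ on $D(\te,\vr_k/2)$. In one step, a deviation $u\le1$ grows to at most $5u+2\e$. So $\vr_{k+i}\ge\min(\vr_k/2,b\beta^{-k-i})$ for $i\le q$. This gives $\alpha_{k+i}\le\alpha_k+1$ and $\alpha_{k+q}\le\max(0,\alpha_k-1)$. Now start at $k_1$, and advance by $q$ steps when $\alpha_k\ge S$ and by one step otherwise.
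\end{proof}

\begin{lemma}\label{l.iter}
Let $\iota=be^{-S}$, and let $\tau$ be late for intervals of length $\iota$. For any curve, any late $j$ and any $\nu\ge1$, the set $U=\{\te\in I:\alpha_k\le S-3\text{ for }j\le k\le j+\nu\tau\}$ has relative measure at most $\pi(S,\tau)^\nu+C\nu e^{-S}$.
\end{lemma}

\begin{proof}
Put $j_i=j+i\tau$. Cut the intersection of $I$ with each $j$-cylinder, starting from the right, into {\em pieces} of length $\iota\beta^{-j}$. Except for the leftmost one, the remainders lie in $\{\te_j<\iota\}$. So they have relative measure at most $C\iota$, and we discard them. In the same way, cut each piece of generation $i$ into pieces of generation $i+1$, which have length $\iota\beta^{-j_{i+1}}$ and lie in $j_{i+1}$-cylinders.

If a piece of generation $i$ meets $U$, then $x_{j_i}$, as a function of $\te_{j_i}$, is a curve of size $S$ over it. Its steepness at time $k$ is at most $\max(S,\alpha_{j_i+k})$. The function $\vr_k$ is $1$-Lipschitz on $k$-cylinders. Hence, on a piece of generation $i+1$ which meets $U$, we have $\alpha_k\le S$ for $j_i\le k\le j_{i+1}$. The total length of the pieces meeting $U$ is therefore multiplied by at most $\pi(S,\tau)$ in each generation.
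\end{proof}

\begin{lemma}[Distortion]\label{l.dist}
Let $j\le t$, $w\ge0$ and $\xi_k=|x_j'(\te)f'_{j,k}|$. Assume that $|x_j'(z)/x_j'(\te)-1|\le1/10$ on $[\te-w,\te]$, and that
$$w\sum_{j\le k<t}\frac{\xi_k}{|x_k|}\le\frac1{20},\qquad\sum_{j\le k<t}\frac{\e\beta^k}{\xi_{k+1}}\le\frac1{10}.$$
Then $\xi_k/2\le|x_k'(z)|\le3\xi_k/2$ on $[\te-w,\te]$, for $j\le k\le t$.
\end{lemma}

\begin{proof}
Let $u_k=x_k'(z)/(x_j'(\te)f'_{j,k})$. Then $|u_{k+1}-u_kx_k(z)/x_k(\te)|\le\e\beta^k/\xi_{k+1}$. As long as $|u_k-1|\le1/2$ on the interval, we get $|u_{k+1}-u_k|\le\frac94w\xi_k/|x_k|+\e\beta^k/\xi_{k+1}$. The claim follows by induction.
\end{proof}

\section{Misiurewicz--Thurston maps}\label{s.mt}
In this section we verify (I)--(III), so that Theorem~\ref{t.intro} follows from Theorem~\ref{t.main}. We use two standard facts, whose constants depend only on $a$.

The first is \cite[Lemma~2.5]{Vi}, whose proof uses only that the fibre maps are $\e$-close to $Q$. There are $\la,c_1,\delta\in(0,1)$ such that, if $x_s\in X$ and $|x_k|\ge\sqrt\e$ for $s\le k<t$, then
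\begin{equation}\label{e.viana}
|f'_{s,t}|\ge c_1\sqrt\e\,e^{\la(t-s)},\qquad\text{and}\qquad|f'_{s,t}|\ge c_1e^{\la(t-s)}\ \text{ if }|x_t|\le\delta .
\end{equation}
The second is binding to the postcritical orbit (cf.\ \cite[\S2.3]{HS}). Let $D_i=(Q^i)'(a)$. Then $|D_i|\asymp\mu^i$ for some $\mu>1$, and we may assume $e^\la\le\mu$. As long as $u_i=(x_s^2+\e)|D_i|$ is below a small constant,
\begin{equation}\label{e.bind}
|x_{s+1+i}-Q^i(a)|\le C_1u_i,\qquad|f'_{s+1,s+1+i}/D_i-1|\le C_1u_i\le1/2,
\end{equation}
and $x_{s+1+i}$ stays at a definite distance from $0$. This also holds for the complex continuations.

Applying \eqref{e.bind} for as long as it is valid, and \eqref{e.viana} afterwards, we obtain for $s<t$
\begin{equation}\label{e.entry}
|x_sf'_{s,t}|\ge c\qquad\text{if $|x_k|\ge\sqrt\e$ for $s\le k<t$ and $|x_t|\le2\e^{1/3}$.}
\end{equation}
We take $\log\beta\le\la/100$. Then (I) follows from \eqref{e.viana}.

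\subsection{Seeds}
Let $\e^{0.4}\le u\le1$ and $\sqrt\e\le y\le2\e^{1/3}$. Let $J$ be an interval in the domain of a curve, contained in a $j$-cylinder. We call $J$ a {\em $(u,y)$-seed at time $j$} if $x_j'$ varies on $J$ by a factor at most $1.05$, and if for each $\te\in J$ there is $j_1\in[j,j+\ell^2]$ with
$$|x_k|>y\ \ (j\le k<j_1),\qquad\sum_{j\le k<j_1}\frac{\e\beta^k}{\xi_{k+1}}\le\frac1{20},\qquad\xi_{j_1}\ge u\max(\beta^{j_1},1/|J|).$$

\begin{lemma}\label{l.seed}
For $\te$ in such a seed, let $t(\te)\ge j$ be the first time with $|x_t|\le y$.
\begin{itemize}
\item[(a)] $|x_k'(\te)|\ge\e\beta^ke^{\la(k-j_1)/2}$ for $j_1\le k\le t(\te)$.
\item[(b)] The set where $t(\te)\le N^2$ and $\te_{t(\te)}\ge\e^{0.01}$ has relative measure at most $\e^{0.01}+\e^{-0.02}y/u$ in $J$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e.viana}, the terms $\e\beta^k/\xi_{k+1}$ with $j_1\le k<t(\te)$ add up to at most $C\e^{0.1}$. Lemma~\ref{l.dist} with $w=0$ gives (a).

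For (b), discard the leftmost part of $J$ of relative length $\e^{0.01}$, and fix the value $t$ of $t(\te)$. By \eqref{e.viana}, $\xi_t\ge cu\max(\beta^t,1/|J|)$. So for $w=\e^{0.011}u/\xi_t$, the interval $[\te-w,\te]$ lies in $J$ and in one $t$-cylinder. By \eqref{e.entry}, $\sum_{j\le k<t}\xi_k/|x_k|\le CN^2\xi_t$, so Lemma~\ref{l.dist} applies. Hence $\{|x_t|\le y\}$ has relative measure at most $4y/(w\xi_t)$ in $[\te-w,\te]$. Apply the covering principle and sum over $t$.
\end{proof}

\subsection{Condition (II)}
Let $\Phi_k(\te)=\sum_{0\le i<k}\beta^i\vp'(\te_i)/D_i$ and $\Phi=\lim\Phi_k$. By the transversality theorem for the quadratic family \cite{Le}, $G=\sum_{i\ge0}1/D_i$ is non-zero.

There is $r\ge1$ such that the circle is covered by finitely many arcs, on each of which one of $\vp',\dots,\vp^{(r+1)}$ is bounded away from zero. On the circle, $\te_i$ is within $i(\beta-1)$ of $\te$. So for $\beta$ close to $1$ and $k$ large, $\Phi_k$ is as $C^r$-close to $G\vp'$ as we wish on each $k$-cylinder. The usual sublevel estimate (e.g., \cite[Lemma~5.3]{BST}) gives $|\{|\Phi_k|\le2u\}|\le C\beta^ku^{1/r}$ for small $u$. Since $|\Phi-\Phi_k|\le Ce^{-\la k/2}$, taking $\log\beta\le\la/(4r)$ we get
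$$|\{|\Phi|\le u\}|\le Cu^{1/(2r)}.$$

Now let $x_0=0$, and let $j$ be the first time with $|D_{j-1}|\ge\e^{-0.95}$. Then $\beta^j\le\e^{-0.01}$. By \eqref{e.bind}, there is no return to $[-2\e^{1/3},2\e^{1/3}]$ up to time $j\ge c\ell$. Moreover $\alpha_j=0$, and
$$x_j'=\e f'_{1,j}\sum_{i<j}\frac{\beta^i\vp'(\te_i)}{f'_{1,i+1}}=\e f'_{1,j}\big(\Phi+O(\e^{0.9})\big).$$
Cut the $j$-cylinders into intervals of length $\e^{0.09}\beta^{-j}$. The remainders have total length at most $C\e^{0.09}$. At a point where $|\Phi|\ge\e^{0.01}$, we have $|x_j'|\ge2\e^{0.08}\beta^j$. By \eqref{e.cauchy}, each of our intervals containing such a point is an $(\e^{0.17},2\e^{1/3})$-seed, with $j_1=j$. The set where $\te_t<\e^{0.01}$ for some $t\le N$ has measure at most $CN\e^{0.01}$. Lemma~\ref{l.seed}(b) now gives (II).

\subsection{Condition (III)}
Put $A=\ell^{1/20}$.

\begin{lemma}\label{l.trial}
If $\beta$ is close to $1$, $N^{1/5}\le S\le2N$ and $\tau=\lceil S^{3/2}\rceil$, then $\pi(S,\tau)\le1-e^{-A^4}$.
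\end{lemma}

Condition (III) follows from this lemma and Lemma~\ref{l.iter}, both applied to $S+3$, with $j=\tau$ and $\nu=\lfloor\sqrt S/2\rfloor$. Indeed, $\nu$ is much larger than $e^{A^4}$.

\begin{proof}
Suppose a curve violates the bound. In this proof, a seed means an $(\e^{0.4},\sqrt\e)$-seed. Let $j_0\le CS$ be the first late time. Let $\mathcal G$ be the set of $\te\in I$ with $\alpha_k\le S$ for $k\le\tau$ and $\te_k\ge\e^{0.01}$ for $j_0\le k\le\tau$. Then $|I\setminus\mathcal G|\le2e^{-A^4}|I|$.

A seed at a time in $[j_0,\tau/2]$ has at most half of its measure in $\mathcal G$. Indeed, $t(\te)>\tau$ forces $\alpha_\tau>S$ by Lemma~\ref{l.seed}(a) and \eqref{e.cauchy}, and the other points of $\mathcal G$ are covered by Lemma~\ref{l.seed}(b).

Let $k_1=\lceil j_0+q(S+5j_0+2)\rceil\le CS$. By the maximal inequality we can fix $\te\in\mathcal G$, in the right half of $I$, such that $|[\te-w,\te]\setminus\mathcal G|\le100e^{-A^4}w$ for all $w\le|I|/2$. Since $\ell^3e^{-A}$ is small, we can also require $\te_k\ge e^{-A}$ for $k_1\le k\le k_1+\ell^3$. Then:
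\begin{itemize}
\item[($*$)] No interval $[\te-w,\te]$ with $0<w\le|I|/2$ contains a seed of length at least $e^{-A^3}w$ at a time in $[j_0,\tau/2]$.
\end{itemize}
We will contradict this.

{\em Step 1: the steepness becomes bounded.} Suppose $k\in[j_0,k_1+\ell^3]$ is thick, and either $\alpha_k\ge\ell$ or $k\ge k_1$. By \eqref{e.cyl}, $[\te-e^{-A}\vr_k/4,\te]$ lies in one $k$-cylinder. By \eqref{e.cartan}, it contains a point where $\vr_k|x_k'|\ge e^{-CA}$. By \eqref{e.cauchy}, it then contains a seed of length $e^{-CA}\vr_k$, against ($*$). So there is no such $k$. Lemma~\ref{l.thick} gives first $\alpha_{k_1}\le\ell+7$, and then $\alpha_k\le7$ for $k_1+\ell^2\le k\le k_1+\ell^3$.

{\em Step 2: a reference orbit.} There is $p\in[k_1+2\ell^2,k_1+4\ell^2]$ such that, along the orbit of $\te$, the numbers $E_k=f'_{p,p+k}$ satisfy
\begin{equation}\label{e.pliss}
|E_k|\ge c_2e^{\la k/2},\qquad|x_{p+k}|\ge\e^{1/3},
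\end{equation}
up to the first $k$ with $|E_k|\ge\e^{-0.66}$. Here $c_2$ depends only on $a$. To see this, consider the times in $[k_1+2\ell^2,k_1+3\ell^2]$, and let $k'$ be the first of them. If $|x_t|<\e^{1/3}$ at one of these times, take $p=t+1$ and use \eqref{e.bind}. Otherwise let $p$ minimise $\log|f'_{k',p}|-\la(p-k')/2$ among them, and note that $p\le k'+2\ell/\la$ by \eqref{e.viana}.

Let $k_0=\lceil A^2\rceil$ and $\Sigma_p=\sum_{k=1}^{k_0}1/E_k$. We have $\Sigma_p=(1+\Sigma_{p+1}+o(1))/E_1$ and $|E_1|\le4$. So, replacing $p$ by $p+1$ if necessary, we may assume $|\Sigma_p|\ge1/10$. With $c_2/4$ in place of $c_2$, \eqref{e.pliss} remains true up to the first $k$ with $|E_k|\ge\e^{-0.65}$.

{\em Step 3: the curve near $\te$.} Let $i=p-\lceil4A/\log\beta\rceil$ and $J_0=[\te-e^{-A}\beta^{-i},\te]$. This interval lies in one $i$-cylinder and meets at most $e^{CA}$ $p$-cylinders. Since $\te_k\ge e^{-A}$ in our range of times, some $k\in[i+A/\log\beta,p-3]$ has $\te_k\ge1/\beta$. Then $g^k$ maps a subinterval of $J_0$ onto $[0,1/\beta)$. Hence $J_0$ contains a $(p-2)$-cylinder $Z$ with $g^{p-2}(Z)=[0,1)$.

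From now on we measure lengths in $J_0$ in the variable $\beta^p\te$, and a dot denotes the derivative in this variable. Since $\alpha_i\le7$, the function $\Gamma=Q^{p-i}\circ x_i$ is bounded by $4$ on a complex $e^{-CA}$-neighbourhood of $J_0$. On each $p$-cylinder, $x_p-\Gamma$ has $C^2$-norm at most $e^{CA}\e$ over $J_0$. Put $v=\e+\sup_{J_0}|\dot\Gamma|$. On intervals of length $e^{-CA}$, the function $\Gamma$ is $\e$-close in $C^2$ to a Taylor polynomial of degree $C\ell$. Markov's inequality for polynomials gives $|\ddot\Gamma|\le e^{CA}v$. Therefore
\begin{equation}\label{e.c2}
|x_p-x_p(\te)|,\ |\dot x_p|,\ |\ddot x_p|\le e^{CA}v\qquad\text{on }J_0 .
\end{equation}
If $v\ge e^{C_2A}\e$, with $C_2$ a large constant, then $|\dot x_p|\ge v/4$ on an interval of length $e^{-CA}$. If $v\ge\e^{0.39}$, this interval contains a seed at time $p$ which violates ($*$). So $v<\e^{0.39}$.

Let $k_2$ be the first $k$ with $v|E_k|\ge\e^{0.35}$. Then $k_0<k_2\le2\ell/\la$. Let $e_k$ be the largest deviation of $x_{p+k}$ from $x_{p+k}(\te)$ over $J_0$. We have $e_{k+1}\le(2|x_{p+k}(\te)|+e_k)e_k+2\e$. By induction and \eqref{e.pliss}, $e_k\le e^{CA}v|E_k|$ for $k\le k_2$, and $\sum_{k\le k_2}e_k/|x_{p+k}(\te)|\le\e^{0.01}$. So all orbits over $J_0$ satisfy
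\begin{equation}\label{e.shadow}
f'_{p,p+k}=E_k(1+O(\e^{0.01})),\qquad|x_{p+k}|>\sqrt\e,\qquad k\le k_2 .
\end{equation}
In particular $\dot x_{p+k_0}=f'_{p,p+k_0}\,(\Delta+O(\e^{1.01}))$, where
$$\Delta(\te')=\dot x_p(\te')+\e\sum_{0\le k<k_0}\beta^k\vp'(\te'_{p+k})/E_{k+1}.$$

{\em Step 4: $|\Delta|\ge e^{-CA}v$ on an interval $J_1\subset J_0$ of length $e^{-CA}$.} If $v\ge e^{C_2A}\e$, this follows from Step~3. Otherwise we use the discontinuity of $g$.

Let $J^+,J^-\subset Z$ be the two adjacent intervals on which $\te'_{p-1}$ ranges over $[0,\iota)$ and $(1-\iota,1)$, respectively, where $\iota=e^{-C_3A}$. Since $\vp$ is periodic, $x_p$ is analytic on $Z$. For $C_3$ large, \eqref{e.c2} shows that $\dot x_p$ varies by $o(\e)$ on $J^+\cup J^-$. For $k\le(\beta-1)^{-1/2}$, we have $\te'_{p+k}=O(\iota)$ on $J^+$ and $\te'_{p+k}=\beta^k(\beta-1)+O(\iota)$ on $J^-$.

Write $\vp'(u)-\vp'(0)=Bu^r+O(u^{r+1})$, with $B\ne0$ and $r\ge1$. By \eqref{e.pliss}, the terms of $\Delta/\e$ with $k>(\beta-1)^{-1/2}$ add up to $o((\beta-1)^r)$ as $\beta\to1$. Hence, for $\te^\pm\in J^\pm$,
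$$\Delta(\te^-)-\Delta(\te^+)=\e B(\beta-1)^r(\Sigma_p+o_\beta(1))+o(\e).$$
Here $o_\beta(1)\to0$ as $\beta\to1$, at a rate depending only on $a$ and $\vp$. Fix $\beta_0$ so that this term is below $1/20$. Then the difference is at least $2c\e$ in absolute value. So $|\Delta|\ge c\e$ on all of $J^+$ or on all of $J^-$, as claimed.

{\em Step 5.} Let $j=p+k_0$. The interval $J_1$ meets at most $e^{CA^2}$ $j$-cylinders. On each of them $|\ddot x_j|\le e^{CA^2}v$, by \eqref{e.c2} and the recursion for $x_k$. Also $|\dot x_j|\ge e^{-CA}v$ on $J_1$. So $J_1$ contains an interval $J$ of length $e^{-CA^2}$, inside one $j$-cylinder, on which $x_j'$ varies by a factor at most $1.05$.

By \eqref{e.shadow}, $\xi_{p+k}\ge\beta^pe^{-CA}v|E_k|$ on $J$, for $k_0\le k\le k_2$. Together with \eqref{e.pliss} and $\beta^{k_2}\le\e^{-0.02}$, this shows that $J$ is a seed at time $j$, with $j_1=p+k_2$. This contradicts ($*$).
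\end{proof}

\section{Preliminaries for the proof of Theorem~\ref{t.main}}\label{s.prel}

\subsection{Anchors}
Fix $\te$ and an orbit in $X$ which avoids $0$ before time $t$. For $s\le t$, take the maximal interval in $\mathbb R$ around $x_s$ on which $f_{s,t}$ has no critical point. Let $R_s(t)$ be the minimum of $1$ and the distance from $x_t$ to the boundary of its image. Then $R_s(t)\le R_{s+1}(t)$ and $R_t(t)=1$.

The inverse branch $\psi_s$ of $f_{s,t}$ is a composition of square roots. It is therefore univalent on $D(x_t,R_s(t))$, with values in $D(0,3)$, and it omits $0$ if $s<t$. Cauchy's estimate and Koebe's theorem give, for $s<t$,
\begin{equation}\label{e.koebe}
|f'_{s,t}|\ge R_s(t)/3,\qquad|x_sf'_{s,t}|\ge R_s(t)/4 .
\end{equation}
We call $s$ an {\em anchor} of $t$ if $R_s(t)<R_{s+1}(t)$. In this case $f_{s,t}$ is monotone between $0$ and $x_s$, and
\begin{equation}\label{e.anchor}
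|f_{s,t}(0)-x_t|=R_s(t).
\end{equation}

\begin{lemma}\label{l.anchor}
Let $s$ be an anchor of $t$.
\begin{itemize}
\item[(a)] $\log(R_{s+1}(t)/R_s(t))\le2d_s+3$.
\item[(b)] If $s<u<t$ and $R_s(t)\le R_u(t)/2$, then $|f_{s,u}(0)|\le9|x_u|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s<u\le t$ and $R_s\le R_u/2$. Then $f_{s,u}(0)=\psi_u(f_{s,t}(0))$, and Koebe's growth theorem gives $|f_{s,u}(0)-x_u|\le4R_s/|f'_{u,t}|$. With \eqref{e.koebe}, this proves (b). For $u=s+1$ it gives $x_s^2\le12R_s/R_{s+1}$, which implies (a). If $R_s>R_{s+1}/2$, then (a) is trivial.
\end{proof}

The next lemma bounds the cumulative effect of close returns.

\begin{lemma}\label{l.depth}
Let $h\ge2$, $\Lambda\ge0$ and $m,M,T\ge1$. Put $r(t)=-\log R_{\max(0,t-T)}(t)$. Let $W$ be the set of non-negative times in $[t_*-(m+1)T,t_*]$. Assume:
\begin{itemize}
\item[(i)] $d_t\le r(t)+\Lambda$ for $t\in W\setminus\{t_*\}$;
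\item[(ii)] each $t\in W$ has at most $M$ anchors $s\ge t-T$ with $d_s<h$;
\item[(iii)] there are no $t_0<\dots<t_m$ in $W$ with $t_i-t_{i-1}\le T$ and $|f_{t_{i-1},t_i}(0)|\le9e^{-h}$ for all $i$.
\end{itemize}
Then $r(t_*)+\Lambda\le7^m(\Lambda+7hM)$.
\end{lemma}

\begin{proof}
Put $B=\Lambda+7hM$, and call $t$ {\em deep} if $d_t\ge h$. Given $t\in W$, we select times $u_1>u_2>\dots$ in $[\max(0,t-T),t)$ for as long as possible. The time $u_1$ is the largest with $R_{u_1}(t)\le e^{-h}$, and $u_{i+1}$ is the largest with $R_{u_{i+1}}(t)\le R_{u_i}(t)/2$. These times are anchors of $t$. Lemma~\ref{l.anchor}(a) gives $r(t)\le h+1+\sum_i(2d_{u_i}+4)$. By (ii),
\begin{equation}\label{e.rec}
r(t)+\Lambda\le B+6\sum_{u_i\text{ deep}}d_{u_i}.
\end{equation}
For $t\in W$, let $\chi(t)\le m-1$ be the largest $k$ for which a sequence $t_0<\dots<t_k=t$ as in (iii) exists. By Lemma~\ref{l.anchor}(b), the deep $u_i$ in $W$ have distinct values of $\chi$. If $t$ is deep, these values are smaller than $\chi(t)$, by \eqref{e.anchor}.

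We claim that $d_t\le7^kB$ for every deep $t<t_*$ with $\chi(t)=k$ and $t\ge t_*-(m-k)T$. This follows by induction on $k$ from (i) and \eqref{e.rec}, because $1+6\sum_{i<k}7^i=7^k$. Applying \eqref{e.rec} to $t_*$ finishes the proof.
\end{proof}

\subsection{Jumps}
A time $t$ is an {\em $h$-jump} if $|x_t|\le e^{-h}R_0(t)$. Jumps are rare for every $\te$.

\begin{lemma}\label{l.jump}
For every $\te$ and $h\ge10$, the set of $x\in X$ which have at least $k$ $h$-jumps in $[0,n)$ has measure at most $C(Cne^{-h}/k)^k$.
\end{lemma}

\begin{proof}
Let $t$ be an $h$-jump of $x$. The monotonicity interval of $f_{0,t}$ around $x$ contains a zero $\zeta$ of $f_{0,t}$. Let $R_\zeta$ be the value of $R_0(t)$ for $\zeta$. Let $U_\zeta(u)$ be the preimage of $[-uR_\zeta,uR_\zeta]$ in this monotonicity interval. Then $x\in U_\zeta(2e^{-h})$. For fixed $t$, the intervals $U_\zeta(1/2)\subset[-3,3]$ are disjoint. By Koebe's theorem, $|U_\zeta(u)|\le Cu|U_\zeta(1/2)|$ for $u\le1/2$.

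Let $t'>t$ be another $h$-jump of $x$, with zero $\zeta'$. The inverse branch of $f_{t,t'}$ is univalent and zero-free on $D(0,R_{\zeta'})$. Its modulus therefore varies by a factor at most $81$ on the disc of half the radius. Hence $U_{\zeta'}(1/2)\subset U_\zeta(162e^{-h})$.

By induction, the set of $x$ with $h$-jumps at $k$ prescribed times has measure at most $6(Ce^{-h})^k$. Now sum over the $\binom nk$ choices of times.
\end{proof}

\subsection{Exceptional parameters}
From now on we assume (I)--(III). Put
$$\sigma=10^{-8},\qquad P=10^{10},\qquad h_0=\lceil N^{\sigma/20}\rceil,\qquad\delta_n=\min(\e^{1/3},e^{-n^\sigma}).$$
As $\e\to0$, both $h_0$ and $N$ grow faster than every power of $\ell$ and more slowly than every power of $1/\e$.

Fix an integer $K_0$ with $\beta^{K_0}\ge1000$. Let $[E]_n$ be the union of the $K_0n$-cylinders which meet $E$. Define
$$\Link_n=\big[\{|f_{0,n}(0)|\le\delta_n\}\big]_n,\qquad\Early=\bigcup_{1\le n\le h_0^{200}}\big[\{|f_{0,n}(0)|\le\e^{1/3}\}\big]_n,$$
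$$\Slow_i=\Big[\Big\{\int_0^{e^{-i}}|f'_{0,i^4}(x)|\,dx\le4\Big\}\Big]_{i^4}.$$
On an $n$-cylinder, the $\te$-derivatives of $f_{0,n}(x)$ and $f_{0,n}'(x)$, $x\in X$, are at most $100^n\e$. So the defining inequalities hold on these sets with $2\delta_n$, $2\e^{1/3}$ and $5$ on the right. In particular $|\Early|\le\e^\kappa$. Since $f_{s,t}$ is even and $|X|\le4$,
\begin{equation}\label{e.slow}
s\text{ is an anchor of }t,\quad t-s\ge i^4,\quad d_s<i\quad\Longrightarrow\quad\te_s\in\Slow_i .
\end{equation}

A time interval $[t,t+n]$, $n\ge1$, is a {\em link} if $\te_t\in\Link_n$. A {\em chain} of $m$ links is a sequence of links $[t_0,t_1],\dots,[t_{m-1},t_m]$. For $i\ge h_0$, let $\Bad_i$ be the union of $\Slow_i$ and the set of $\te$ for which a chain of $\lceil\log i\rceil$ links, each of length at most $i^{200}$, starts at time $0$. It is a union of $i^{202}$-cylinders.

\begin{lemma}\label{l.count}
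Let $E$ be a union of $k$-cylinders with $|E|\le p$, where $e^{-k}\le p\le1$, and let $h\ge1$. In a given window of $n$ consecutive times, $\te_t$ visits $E$ at most $C(pn+kh)$ times, except for a set of $\te$ of measure $Cke^{-h}$.
\end{lemma}

\begin{proof}
Split the window into residue classes modulo a large multiple of $k$. By \eqref{e.ly}, $u$ visits in a class with $n'$ elements have probability at most $K\binom{n'}u(Kp)^u$. This is at most $Ke^{-h}$ when $u\ge e^2Kpn'+h$.
\end{proof}

\section{Freezing the parameter on blocks}\label{s.switch}
Given $n>N$, put
$$h=\lceil n^{\sigma/20}\rceil,\quad m=m_n=\lceil\log h\rceil,\quad H=h^{10},\quad L=H^{1000},\quad L_1=L^{1000},\quad T=L_1^2 .$$
Then $T\le n^{1/50}$ and $T^\sigma\le h^{1/5}$. A time interval is {\em $n$-free} if it contains no chain of $m_n$ links which all have length less than $n$. The aim of this section is the following estimate.

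\begin{proposition}\label{p.main}
Let $n>N$, and assume $|\Bad_i|\le2i^{-P}$ for $h_0\le i\le L$. Consider a curve and a late time $j$. Outside a subset of $I$ of relative measure $e^{-\sqrt h}$, the following holds. If $j$ is thick, $\alpha_j\ge n^{1/5}$, $j\le t\le j+n$ and $[j,t]$ is $n$-free, then $d_t\le H$, $\alpha_t\ge\la(t-j)/4$, and
\begin{equation}\label{e.growth}
\log|f'_{s,u}|\ge\la(u-s)/2-L_1\qquad\text{for }j\le s\le u\le t .
\end{equation}
\end{proposition}

We first treat one block of length $L$ with a frozen parameter. Let $\eta=\la/24$ and
$$Y=h_0^{210}\,1_{\Early}+\sum_{i=h_0}^Li^{301}\,1_{\Bad_i}.$$
This function is constant on $L^{202}$-cylinders.

\begin{lemma}\label{l.block}
For every $\te$, the following holds for all $x\in X$ outside a set of measure $e^{-\sqrt L/2}$. If $d_t\le2H$ for all $t<L$, then
$$\sum_{t<L,\ d_t\ge0.4\ell}d_t\le\eta L+\sum_{t<L}Y(\te_t).$$
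\end{lemma}

\begin{proof}
All counts refer to the times in $[0,L)$. Let $\mathsf J_i$ be the number of $i$-jumps. Let $\mathsf B_i$ and $\mathsf E$ be the numbers of visits of $\te_t$ to $\Bad_i$ and to $\Early$. Let $V(k)$ be the number of times with $d_t\ge k$.

Suppose $s$ is an anchor of $t$ with $t-s>i^{200}$, and put $k=\lfloor(t-s)^{1/4}\rfloor\ge i^{50}$. By \eqref{e.slow}, either $d_s\ge k$ or $\te_s\in\Bad_k$. So the number of $t_*$ such that some $t\in[t_*-i^{201},t_*]$ has such an anchor is at most
$$O_i=\sum_{i^{50}\le k\le L}k^5(V(k)+\mathsf B_k).$$
Let $h_0\le i\le H$, and consider any other $t_*$ such that $[t_*-i^{201},t_*]$ contains no $i$-jump and no visit to $\Bad_i$. Lemma~\ref{l.depth} applies with $i,i,\lceil\log i\rceil,i^4,i^{200}$ in place of $h,\Lambda,m,M,T$. Indeed, on $W$ we have $r(t)=-\log R_0(t)$, condition (ii) follows from \eqref{e.slow}, and the steps in (iii) would be links. It gives $d_{t_*}<i^{10}$. Therefore
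$$V(i^{10})\le2i^{201}(\mathsf J_i+\mathsf B_i)+O_i .$$
Let $\Sigma=\sum_{k\ge h_0^{10}}k^9V(k)$, which is a finite sum. We have $\Sigma\le C\sum_{i=h_0}^Hi^{99}V(i^{10})$, and
$$\sum_{i\ge h_0}i^{99}O_i\le\sum_{h_0^{50}\le k\le L}k^7(V(k)+\mathsf B_k).$$
Since $h_0$ is large, the terms $k^7V(k)$ can be absorbed in $\Sigma$. We get
$$\Sigma+h_0^{10}O_{h_0}\le\sum_{i=h_0}^Hi^{301}\mathsf J_i+\sum_{i=h_0}^Li^{301}\mathsf B_i .$$
The depths which are at least $h_0^{10}$ add up to at most $\Sigma$.

Next let $d_t\ge0.4\ell$, and suppose $t$ is not an $(\ell/20)$-jump. Then $R_0(t)\le\e^{0.35}$. By \eqref{e.anchor}, the first anchor $s$ of $t$ satisfies $|f_{s,t}(0)|\le\e^{1/3}$. Hence $V(0.4\ell)\le\mathsf J_{\ell/20}+h_0^{200}\mathsf E+O_{h_0}$. Altogether,
$$\sum_{d_t\ge0.4\ell}d_t\le\Sigma+h_0^{10}V(0.4\ell)\le\sum_{t<L}Y(\te_t)+h_0^{10}\mathsf J_{\ell/20}+\sum_{i=h_0}^Hi^{301}\mathsf J_i .$$
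By Lemma~\ref{l.jump}, $\mathsf J_i\le Le^{-i/2}+\sqrt L$ outside a set of measure $Ce^{-\sqrt L}$. We use this for $i=\ell/20$ and for $h_0\le i\le H$. The last two terms then add up to less than $\eta L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Write $S=n^{1/5}$. We consider only those $\te$ for which $j$ is thick and $\alpha_j\ge S$. After removing a set of relative measure $n^Ce^{-ch}$, we may assume:
\begin{itemize}
\item[(1)] $\te_k\ge e^{-h}$ for $j\le k\le j+2n$;
\item[(2)] $\vr_j|x_j'(\te)|\ge e^{-h}$;
\item[(3)] $\te_k\in\Slow_h$ for at most $h^6/2$ times $k\in[j,j+n]$;
\item[(4)] $\sum Y(\te_k)\le\eta L_1$ over any $L_1$ consecutive times in $[j,j+2n]$.
\end{itemize}
Here (1) uses that $j$ is late, and (2) follows from (1), \eqref{e.cyl}, \eqref{e.cartan} and the covering principle. For (3) and (4) we use Lemma~\ref{l.count}. It bounds the number in (3) by $C(nh^{-P}+h^5)$, and the sum in (4) by $CL_1(h_0^{210}\e^\kappa+\sum_{i\ge h_0}i^{301-P})+CL^{505}$.

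Put $r(k)=-\log R_{\max(j,k-T)}(k)$. Call a time $k\ge j$ {\em regular} if $d_k\le r(k)+4h$. Divide the times from $j$ on into blocks of length $L$, and call a block {\em regular} if, summing over its times,
$$\sum_{d_k>\ell/2}d_k\le2\eta L+2\sum Y(\te_k).$$
For $j\le t\le j+n$, let $\Omega_t$ be the set of remaining $\te$ such that $[j,t]$ is $n$-free and all times and blocks contained in $[j,t)$ are regular.

{\em Estimates on $\Omega_t$.} Apply Lemma~\ref{l.depth} to the orbit starting at time $j$, with $\Lambda=4h$ and $M=h^6$. Condition (ii) follows from (3) and \eqref{e.slow}. Condition (iii) holds because $9e^{-h}\le\delta_k$ for $k\le T$. We obtain $r(k)+4h\le H$ for $j\le k\le t$. So $d_k\le H$ for $j\le k<t$, and also for $k=t$ if $t$ is regular.

By (4), the depths larger than $\ell/2$ in any $[s,u)\subset[j,t)$ add up to at most $4\eta(u-s)+2\eta L_1+2HL$. With \eqref{e.exp}, this gives \eqref{e.growth}. Together with (2), it follows that
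\begin{equation}\label{e.steep}
\xi_k=|x_j'(\te)f'_{j,k}|\ge\beta^ke^{S/2+\la(k-j)/4},\qquad j\le k\le t .
\end{equation}
Let $w=e^{-3h-r(t)}/\xi_t$ and $J=[\te-w,\te]$. We check the hypotheses of Lemma~\ref{l.dist}. Using \eqref{e.koebe} for $k\ge t-T$ and \eqref{e.growth} for $k<t-T$, we get
$$w\sum_{j\le k<t}\frac{\xi_k}{|x_k|}=e^{-3h-r(t)}\sum_{j\le k<t}\frac1{|x_kf'_{k,t}|}\le e^{-3h}(4T+1).$$
The same two estimates give $|f'_{j,t}|\ge e^{-r(t)}/3$, so $w\le3e^{-2h}\vr_j$. By (2) and \eqref{e.cauchy}, $x_j'$ is almost constant on $J$. The last hypothesis follows from \eqref{e.steep}.

Hence $|x_t'|\ge\xi_t/2$ on $J$. By \eqref{e.cauchy} and \eqref{e.steep}, this gives $\alpha_t\ge\la(t-j)/4$. Also $\beta^tw\le e^{-S/2}$, so by (1) the interval $J$ lies in one $(t+L^{203})$-cylinder.

It remains to bound the measure of the sets on which regularity fails for the first time.

{\em Irregular times.} Fix an integer $0\le\rho\le H$. Let $E$ be the set of $\te\in\Omega_t$ for which $\lceil r(t)\rceil=\rho$ and $t$ is not regular. On $E$ we have $|x_t|\le e^{1-\rho-4h}$. For $\te\in E$, this gives
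$$|J\cap E|\le4e^{1-\rho-4h}/\xi_t\le Ce^{-h}|J| .$$
By the covering principle, $|E|\le Ce^{-h}|I|$.

{\em Irregular blocks.} Let $[t,t+L)$ be a block. Let $E$ be the set of $\te\in\Omega_t$ for which this block is not regular, although all depths in it are at most $H$. Take $\te\in E$ and $\te'\in J\cap E$. During the block, the values of $Y$ along $\te$ and $\te'$ agree.

We compare the orbit of $\te'$ with the orbit of the point $x_t(\te')$ under the maps belonging to $\te$. Within the block they differ by at most $8^Le^{-S/2}$, which is much smaller than $e^{-H}$. So their depths differ by at most $1$. Consequently $x_t(\te')$ lies in the exceptional set which Lemma~\ref{l.block} assigns to the parameter $\te_t$. Thus
$$|J\cap E|\le2e^{-\sqrt L/2}/\xi_t\le2e^{3h+H-\sqrt L/2}|J|\le e^{-h}|J| ,$$
and $|E|\le Ce^{-h}|I|$. Summing over $t$ and $\rho$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t.main} via a tree expansion}\label{s.proof}

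\subsection{Summing over trees}
A link of length $k$ is {\em primitive} if $k\le N$, or if $k>N$ and it is $k$-free. Let $\mathcal P_k$ be the set of $\te$ for which $[0,k]$ is a primitive link. It is a union of $K_0k$-cylinders. Put $p_k=\e^\kappa$ for $k\le N$ and $p_k=\exp(-k^{\sigma/50})$ for $k>N$. By (II), every link has length $k\ge\kappa\ell$, and for such $k$ we have $p_k\ge e^{-k}$.

\begin{lemma}\label{l.tree}
Assume $|\mathcal P_k|\le p_k$ for all $k<n$. Then the set of $\te$ for which a chain of $\nu$ links, each of length less than $n$, starts at time $0$ has measure at most $e^{-P^2\nu}$.
\end{lemma}

\begin{proof}
First fix finitely many time intervals with disjoint interiors and lengths in $[\kappa\ell,n)$. We bound the probability that all of them are primitive links. List those with length in $[2^i,2^{i+1})$ from left to right, and distribute them cyclically into $K_1$ groups. If the constant $K_1$ is large, the members of a group are far enough apart for \eqref{e.ly}. So the event belonging to one group has measure at most $\prod K^2p_k$, where $k$ runs over the lengths in the group.

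The intersection of these events has measure at most the minimum of their measures. We bound this minimum by the product of the measures raised to the powers $1/(2K_1i^2)$, which add up to less than $1$. So our probability is at most $\prod\omega_k$, taken over all the intervals, where
$$\omega_k=(K^2p_k)^{1/(2K_1\log_2^2k)} .$$
For $k\le N$ we have $\omega_k\le\exp(-c\ell^{1/2})$. Hence $\sum_{k\ge\kappa\ell}\omega_k\to0$ as $\e\to0$.

A non-primitive link of length $k$ contains a chain of $m_k$ shorter links. Choosing such chains recursively, we attach to every link a finite tree whose leaves are primitive links with disjoint interiors. Give a tree the weight $\prod\omega_k$, taken over its leaves. Let $W_i$ be the total weight of all possible trees of height at most $i$ whose root starts at a given time. A chain inside a link of length $k$ has at most $k$ possible starting times, so
$$W_{i+1}\le\sum_k\omega_k+\sum_{k>N}k\,W_i^{m_k}.$$
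Since $m_k\ge(\sigma/20)\log k$, we have
\begin{equation}\label{e.mk}
e^{-P^2m_k}\le k^{-5P}.
\end{equation}
By induction, $W_i\le e^{-P^2}$ for all $i$, if $\e$ is small. A chain of $\nu$ links gives $\nu$ consecutive trees, and the lemma follows from the union bound.
\end{proof}

\subsection{Induction on the length}
We prove the following statements for all $n\ge N$.
\begin{itemize}
\item[(A$_n$)] $|\mathcal P_k|\le p_k$ for $k\le n$.
\item[(B$_n$)] $|\Slow_i|\le i^{-P}$ for $h_0\le i\le n^{1/4}$.
\item[(C$_n$)] $\pi(S,S^2)\le1/2$ for all integers $S\ge N^{1/5}$ such that $S\le N$ or $S^{6/5}\le n$.
\end{itemize}

{\em The case $n=N$.} Statements (A$_N$) and (C$_N$) follow from (II) and (III).

For (B$_N$), remove those $\te$ for which $|f_{s,t}(0)|\le\e^{1/3}$ for some $0\le s<t\le N$. They have measure at most $KN\e^\kappa\le N^{-P}$. Take any other $\te$ and a time $t<i^4$ with $d_t>\ell/2$. By \eqref{e.anchor}, $R_0(t)>\e^{0.35}$. So $t$ is an $(\ell/20)$-jump, and $d_t\le3i$ unless $t$ is a $2i$-jump.

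By Lemma~\ref{l.jump}, at least half of the points of $[0,e^{-i}]$ have, before time $i^4$, no $2i$-jump and fewer than $i$ $(\ell/20)$-jumps. For these points, \eqref{e.exp} gives $\log|f'_{0,i^4}|\ge\la i^4-\ell-9i^2$. Hence the integral defining $\Slow_i$ exceeds $5$, and $\te\notin\Slow_i$.

{\em The induction step.} Let $n>N$, and assume the three statements for $n-1$. By Lemma~\ref{l.tree}, the hypothesis of Proposition~\ref{p.main} holds. By the same lemma and \eqref{e.mk}, an interval of at most $3n$ times fails to be $n$-free with probability at most
\begin{equation}\label{e.free}
3Kn\cdot n^{-5P}\le n^{-4P}.
\end{equation}
The same bound holds for the relative measure in $I$ if these times are late for $I$.

Consider a curve of size $S_0\le n$, with first late time $j_0$. Put $S=\lceil n^{1/5}\rceil+10$ and $j_1=\lceil j_0+q(S_0+5j_0+2)\rceil$. Suppose no thick time $j\in[j_0,j_1+S^3]$ has $\alpha_j\ge S-10$. Then Lemma~\ref{l.thick} gives $\alpha_k\le S-3$ on $[j_1,j_1+S^3]$. By (C$_{n-1}$) and Lemma~\ref{l.iter}, this happens with relative measure at most $2^{-S}+CSe^{-S}$. Applying Proposition~\ref{p.main} to every $j$ in this range, we conclude:
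\begin{itemize}
\item[($**$)] Outside a subset of $I$ of relative measure $p_n/2$, there is a late time $j\le C(S_0+1)+2n^{3/5}$ such that the conclusions of Proposition~\ref{p.main} hold for all $t\in[j,j+n]$ for which $[j,t]$ is $n$-free.
\end{itemize}
For a constant $x\in X$, this gives an exceptional set $E_n(x)\subset[0,1)$ of measure at most $p_n$, and we have $j\le3n^{3/5}$ outside it.

{\em Proof of} (A$_n$). Let $\te\in\mathcal P_n$ and $x=0$. Then $[0,n]$ is $n$-free, while $d_n\ge n^\sigma-1>H$. So $\mathcal P_n\subset E_n(0)$.

{\em Proof of} (B$_n$). Only the case $n=i^4$ is new. Put $h'=\lceil n^\sigma\rceil+3$. Outside a set of measure $n^{-P}$, the parameter $\te$ has the following three properties.
\begin{itemize}
\item The interval $[0,n]$ is $n$-free, by \eqref{e.free}.
\item There are at most $(h')^6/2$ visits to $\Slow_{h'}$ in $[0,n]$, by (B$_{n-1}$) and Lemma~\ref{l.count}.
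\item We have $\te\notin E_n(x)$ for at least three quarters of the points $x\in[0,e^{-i}]$, by Fubini's theorem.
\end{itemize}
By Lemma~\ref{l.jump}, at least half of the points $x\in[0,e^{-i}]$ satisfy $\te\notin E_n(x)$ and have no $2i$-jump before time $n$. For such $x$, apply Lemma~\ref{l.depth} with $h',2i,m_n,(h')^6,n$ in place of $h,\Lambda,m,M,T$. This is allowed because $9e^{-h'}\le\delta_k$ for $k\le n$. It gives $d_t\le7^{m_n}(2i+7(h')^7)\le n^{0.3}$ for $t<j$. Together with \eqref{e.growth},
$$\log|f'_{0,n}(x)|\ge-3n^{0.9}+\la(n-j)/2-L_1\ge\la n/4 .$$
Hence the integral defining $\Slow_i$ exceeds $5$, and $\te\notin\Slow_i$.

{\em Proof of} (C$_n$). Only an integer size $S_0$ with $\lceil S_0^{6/5}\rceil=n$ is new. In ($**$) we then have $j+n<3n\le S_0^2$. By \eqref{e.free}, $\alpha_{j+n}\ge\la n/4>S_0$ outside a set of relative measure $p_n+n^{-4P}<1/2$.

This completes the induction.

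\subsection{Conclusion}
Fix $x\in X$. By ($**$) and \eqref{e.free}, for each $n>N$ and all $\te$ outside a set of measure $p_n+n^{-4P}$, we have
$$d_n\le n^\sigma,\qquad\log|f'_{\lfloor n/2\rfloor,n}|\ge\frac\la2\big(n-\lfloor n/2\rfloor\big)-n^{1/100}.$$
By the Borel--Cantelli lemma, for almost every $\te$ both inequalities hold for all large $n$. Adding the second one along the times $n,\lfloor n/2\rfloor,\lfloor n/4\rfloor,\dots$, we obtain
$$\sum_{0\le k<n,\ x_k\ne0}\log|2x_k|\ge\frac\la2\,n-Cn^{1/100}-C(\te,x).$$
This proves Theorem~\ref{t.main}, and with it Theorem~\ref{t.intro}. \qed

\end{document}
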